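\documentclass[letterpaper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label=\textnormal{(\alph*)}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\title{Thickness of primitive coherent configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Primitive coherent configurations are the highly regular structures at the core of the graph isomorphism problem. Babai conjectured that, apart from exceptions built from Johnson schemes, their automorphism groups have polylogarithmic thickness. This means that they involve alternating groups of at most polylogarithmic degree. Published proofs cover configurations of rank at most four and distance-regular graphs of bounded diameter.

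We prove the conjecture without any restriction on the rank, using Eberhard's corrected list of exceptions: a primitive coherent configuration on $n$ vertices is a Cameron sandwich, or its automorphism group has thickness $O(\log^9 n)$.

The proof uses near twins and chunks resembling those that Ra{\ss}mann and Schweitzer use for tournaments. A large alternating section produces one chunk, and we show by a combinatorial argument that one chunk suffices to classify the configuration.
\end{abstract}

\paragraph{Statement of AI use.}
The proofs and the text of this paper were produced by Claude, an AI system.

\section{Introduction}
A standard strategy in isomorphism testing is to refine a coloring of the pairs of vertices until it exposes an invariant subset or an invariant partition. When it exposes neither, the result is a primitive coherent configuration. These structures are central to Babai's quasipolynomial isomorphism algorithm~\cite{Babai16}. They also generalize primitive permutation groups, since the orbits of such a group on pairs form a primitive coherent configuration.

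For groups, we know which examples are very symmetric. Using the classification of finite simple groups, Cameron~\cite{Cameron} showed that a primitive group has quasipolynomial order unless it lies between $(A_m)^r$ and $S_m\wr S_r$, acting on $r$-tuples of $\kappa$-subsets of an $m$-set. The configurations of these groups are the Cameron schemes. However, the automorphism group of a primitive coherent configuration need not be primitive, or even transitive, so Cameron's theorem does not apply to it.

Babai conjectured that the consequences of the theorem hold nevertheless (see~\cite{Babai18,Kivva4}). One of his conjectures concerns the \emph{thickness} $\theta(G)$ of a group $G$, which is the largest $t$ such that the alternating group $A_t$ is a quotient of a subgroup of $G$. This parameter controls the efficiency of Luks's group-theoretic method. The conjecture states that $\theta(\Aut(\X))$ is polylogarithmic in the number of vertices for every primitive coherent configuration $\X$ other than the Cameron schemes. Two stronger conjectures state that $\Aut(\X)$ then has quasipolynomial order, and that each nontrivial automorphism moves a constant fraction of the vertices.

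Eberhard~\cite{Eberhard} found that the list of exceptions is too short. He constructed primitive coherent configurations on $m^8$ vertices that admit $(S_m)^8$ but are not Cameron schemes. He proposed to allow all configurations that lie between a tensor power of a Johnson scheme and the corresponding full Cameron scheme. We refer to these as \emph{Cameron sandwiches}.

\textbf{Our result.} We prove the thickness conjecture with this list of exceptions. Every primitive coherent configuration $\X$ on $n$ vertices that is not a Cameron sandwich satisfies $\theta(\Aut(\X))=O(\log^9 n)$ (Theorem~\ref{thm:main}). The implied constant is absolute. In particular, it does not depend on the rank. We do not settle the two stronger conjectures.

\textbf{Techniques.} We take the terms near twin and chunk from the isomorphism test of Ra{\ss}mann and Schweitzer for tournaments of bounded VC dimension~\cite{RS}. They study the graph formed by near twins, that is, by vertices with similar neighborhoods. An orientation argument going back to Grohe and Neuen~\cite{GN} bounds its degree, and a packing lemma bounds the number of its components. The components are then enlarged to \emph{chunks}, outside of which near twins are exact twins.

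Our chunks are an approximate analogue, in which errors are measured separately in each color, relative to its degree. This matters because a configuration can have very many colors of very different degrees. Babai's Unaffected Stabilizer Theorem turns a large alternating section into such a chunk. After this step, no group is used.

The difficulty is that the chunk may be a tiny part of the configuration, and coherence only lets us transport statements about triples of vertices to the other parts. An orientation argument provides the statement we need: the pairs of near twins that a given vertex distinguishes form a sparse graph (Lemma~\ref{lem:sparse}). We also use an entropy bound. Together they show that every neighborhood in a suitable near-twin graph splits into $k=O(\log n)$ approximate cliques. Consequently, various densities are close to multiples of $1/k$. Rounding them gives an exact metric, then a representation of the vertices as $k$-sets, and finally a product of Johnson graphs.

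\textbf{Further related work.} Babai~\cite{Babai81} bounded the number of automorphisms of a nontrivial primitive coherent configuration by $\exp(\widetilde O(n^{1/2}))$. Sun and Wilmes~\cite{SW} improved this to $\exp(\widetilde O(n^{1/3}))$, with known exceptions. The resulting bound $\widetilde O(n^{1/3})$ on the thickness is the best published one we know for arbitrary rank. Babai proved the thickness conjecture for strongly regular graphs~\cite{Babai14}. Kivva proved it for rank four~\cite{Kivva4} and for distance-regular graphs of bounded diameter~\cite{KivvaDRG}. These proofs bound the number of fixed vertices of an automorphism.

We borrow two ideas from this line of work. One is that a fixed neighbor of a vertex is also a neighbor of its image~\cite{Babai14}. The other is to extract large cliques from counts of common neighbors, as in the work of Metsch~\cite{Metsch} and in~\cite{SW}. The use of entropy increments to compare walks from adjacent vertices is standard for random walks on groups~\cite{KV,EK}.

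\section{Preliminaries}

\paragraph{General notation.} We write $\log$ for the binary logarithm, and $x=y\pm z$ for $|x-y|\le z$. All constants in $O(\cdot)$ are absolute. For a set $u$, we abbreviate $(u\setminus\{a\})\cup\{b\}$ by $u-a+b$.

\paragraph{Coherent configurations.} A \emph{homogeneous coherent configuration} $\X=(V,c)$ consists of a set $V$ of $n\ge2$ vertices and a coloring $c$ of $V^2$ such that
\begin{enumerate}
\item the diagonal is a color class, whose color we call $0$,
\item the color $i=c(u,v)$ determines the color $i^*=c(v,u)$, and
\item for all colors $i,i'$, the number of vertices $x$ with $c(u,x)=i$ and $c(v,x)=i'$ depends only on $c(u,v)$.
\end{enumerate}
Its \emph{rank} is the number of colors, and its automorphisms are the permutations of $V$ that preserve every color. It is \emph{primitive} if each color other than $0$ forms a connected digraph. In that case, equality and $V^2$ are the only equivalence relations that are unions of color classes.

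Put $i(u)=\{v: c(u,v)=i\}$. The \emph{degree} $d_i=|i(u)|$ does not depend on $u$, and $d_i=d_{i^*}$. We will use the following consequences of coherence.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F:count} Let $c(u,u')=j$ and $p=|i(u)\cap i'(u')|$. Consider the $nd_jp$ triples $(v,w,x)$ with $c(v,w)=j$, $c(v,x)=i$ and $c(w,x)=i'$. Every pair $(v,x)$ of color $i$ lies in $pd_j/d_i$ of them, and every pair $(w,x)$ of color $i'$ lies in $pd_j/d_{i'}$ of them. In particular, in a uniformly random triple with prescribed colors, each pair is uniform in its color class.
\item\label{F:walk} Consider a random walk from $u$ in which every step goes to a uniformly random neighbor in a prescribed color or set of colors. The probability that it ends in $v$ depends only on $c(u,v)$. Hence, conditioned on ending in $i(u)$, its end is uniform in $i(u)$.
\end{enumerate}
For $c(u,u')=j$, we define the \emph{overlap}
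\[h_j(i)=|i(u)\cap i(u')|/d_i.\]
Note that $h_j(i)=h_{j^*}(i)$. By~\ref{F:count}, if $c(v,x)=i$, then $h_j(i)$ is also the fraction of vertices $w\in j(v)$ with $c(w,x)=i$.

\begin{definition}\label{def:sandwich}
The configuration $\X$ is a \emph{Cameron sandwich} if $V$ can be identified with the set of $r$-tuples of $\kappa$-subsets of an $m$-set, for some $r\ge1$ and $1\le\kappa\le m/2$, such that
\begin{enumerate}
\item the vector $(|u_1\setminus w_1|,\dots,|u_r\setminus w_r|)$ determines $c(u,w)$, and
\item $c(u,w)$ determines this vector up to the order of its entries.
\end{enumerate}
\end{definition}
The configuration of rank two is the case $r=\kappa=1$.

\paragraph{Permutation groups.} We need two results on alternating groups. The first is a special case of a theorem of Jordan and Liebeck.

\begin{lemma}[{see \cite[Theorem 5.2A]{DM}}]\label{lem:JL}
Let $|\Omega|=t\ge10$, let $1\le s\le t/4$ be an integer, and let $H\le\Alt(\Omega)$ have index less than $\binom ts$. Then there is an $H$-invariant set $\Sigma\subseteq\Omega$ with $|\Sigma|<s$ and $\Alt(\Omega\setminus\Sigma)\le H$.
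\end{lemma}

\begin{lemma}[Unaffected Stabilizer Theorem~\cite{Babai16}]\label{lem:UST}
Let $K\le\Sym(V)$, and let $\pi\colon K\to\Alt(\Delta)$ be a surjective homomorphism, where $|\Delta|>\max\{8,2+\log|V|\}$. Let $U$ be the set of those $v\in V$ whose stabilizer satisfies $\pi(K_v)=\Alt(\Delta)$. Then $\pi$ maps the pointwise stabilizer of $U$ in $K$ onto $\Alt(\Delta)$.
\end{lemma}
Our proof depends on the classification of finite simple groups only through Lemma~\ref{lem:UST}.

\section{Thickness and near twins}
Throughout, $\X=(V,c)$ is a primitive coherent configuration on $n$ vertices. For $C\subseteq V$, we call $u'$ an \emph{$\eps$-near twin of $u$ outside $C$} if
\[|i(u)\setminus(i(u')\cup C)|\le\eps d_i\qquad\text{for every color }i.\]

\begin{definition}
An \emph{$\eps$-chunk} is a nonempty set $C\subseteq V$ such that
\begin{enumerate}[label=(C\arabic*)]
\item\label{C:entry} $|i(u)\cap C|\le\eps d_i$ for every $u\notin C$ and every color $i$, and
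\item\label{C:twin} for every $u\in C$, some vertex $u'\notin C$ is an $\eps$-near twin of $u$ outside $C$.
\end{enumerate}
\end{definition}

The example to keep in mind is the Johnson scheme on the $\kappa$-subsets of an $m$-set. The subsets containing a fixed element form a $\frac{\kappa}{m-\kappa}$-chunk, and a near twin is obtained by exchanging that element. Any large alternating section gives rise to a similar set.

\begin{lemma}\label{lem:chunk}
If $t=\theta(\Aut(\X))\ge20\log n$, then $\X$ has an $\eps$-chunk with $\eps=11(\log n)^2/t$.
\end{lemma}
\begin{proof}
Choose $K\le\Aut(\X)$ and a surjective homomorphism $\pi\colon K\to\Alt(\Omega)$ with $|\Omega|=t$. For each vertex $v$, the group $\pi(K_v)$ has index at most $n$. Lemma~\ref{lem:JL} with $s=\lfloor\log n\rfloor+1$ yields a $\pi(K_v)$-invariant set $\sigma(v)$ with $|\sigma(v)|\le\log n$ and $\Alt(\Omega\setminus\sigma(v))\le\pi(K_v)$. Its complement is the unique largest orbit of $\pi(K_v)$, so $\sigma(v^g)=\sigma(v)^{\pi(g)}$ for all $g\in K$.

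Fix $\alpha\in\Omega$ and put $C=\{v:\alpha\in\sigma(v)\}$. By Lemma~\ref{lem:UST}, not all sets $\sigma(v)$ are empty. Since $\pi(K)$ is transitive, $C$ is nonempty.

For every vertex $u$, the group $K_u$ preserves $i(u)$ and acts transitively on $\Omega\setminus\sigma(u)$. Thus all $\beta\notin\sigma(u)$ lie in equally many of the sets $\sigma(v)$ with $v\in i(u)$, and hence
\begin{equation}\label{eq:generic}
|\{v\in i(u):\beta\in\sigma(v)\}|\le\frac{\log n}{t-\log n}\,d_i\qquad\text{for all }\beta\notin\sigma(u).
\end{equation}
This proves~\ref{C:entry}.

Now let $u\in C$. Choose $\Delta\subseteq\Omega$ of size $\lfloor\log n\rfloor+9\le10\log n$ with $\Delta\cap\sigma(u)=\{\alpha\}$. If $\sigma(v)\cap\Delta=\emptyset$, then the stabilizer of $v$ in $\pi^{-1}(\Alt(\Delta))$ maps onto $\Alt(\Delta)$. By Lemma~\ref{lem:UST}, some $g\in\pi^{-1}(\Alt(\Delta))$ fixes all such vertices and satisfies $\alpha^{\pi(g)}\ne\alpha$. Then $u'=u^g$ is not in $C$. A vertex $v\in i(u)\setminus(i(u')\cup C)$ is moved by $g$, so $\sigma(v)$ meets $\Delta\setminus\{\alpha\}$. Summing~\eqref{eq:generic} over $\beta\in\Delta\setminus\{\alpha\}$ proves~\ref{C:twin}.
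\end{proof}

For the rest of the argument, we fix an $\eps$-chunk $C$ with
\[\eps\le\eps_0/\log^7n,\]
where $\eps_0>0$ is a sufficiently small absolute constant. Our goal is to show that $\X$ is a Cameron sandwich. For each $u\in C$ we choose a vertex $u'$ as in~\ref{C:twin}. We call $u'$ the \emph{partner} of $u$ and $c(u,u')$ the \emph{type} of $u$. Applying~\ref{C:twin} to $u$ and~\ref{C:entry} to $u'$ gives
\begin{equation}\label{eq:overlap}
|i(u)\setminus C|/d_i=h_j(i)\pm\eps\qquad\text{for every $u\in C$ of type $j$ and every color $i$.}
\end{equation}

The next lemma no longer mentions the location of the chunk. It is our means of reaching the rest of the configuration.

\begin{lemma}\label{lem:sparse}
Let $j$ be a type, $x\in V$ and $A\subseteq V$. At most $4\eps d_j|A|$ pairs $(v,w)\in A^2$ of color $j$ satisfy $c(v,x)\ne c(w,x)$.
\end{lemma}
\begin{proof}
Take $u\in C$ of type $j$ with partner $u'$. For colors $i\ne i'$, put $B_{i,i'}=i(u)\cap i'(u')$. Call $(i,i')$ \emph{ascending} if at least half of $B_{i,i'}$ lies in $C$. For fixed $i$, the sets $B_{i,i'}$ of the non-ascending pairs have total size at most $2\eps d_i$, by~\ref{C:twin}. For fixed $i'$, the sets $B_{i,i'}$ of the ascending pairs have total size at most $2\eps d_{i'}$, by~\ref{C:entry} for $u'$.

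Charge a pair $(v,w)$ as in the statement to $w$ if $(c(v,x),c(w,x))$ is ascending, and to $v$ otherwise. By~\ref{F:count}, each vertex receives at most $2\eps d_j$ charges of either kind.
\end{proof}

We also need to know that random walks leave the chunk quickly. Put $S=\lceil8\ln n\rceil$.

\begin{lemma}\label{lem:escape}
Let $u\in C$ have type $j$. With probability at least $2/3$, the random walk in color $j$ starting at $u$ leaves $C$ within $S$ steps.
\end{lemma}
\begin{proof}
Let $\mu^s_v$ be the distribution of the walk from $v$ after $s$ steps. By~\ref{F:walk}, its entropy $H_s\in[0,\ln n]$ does not depend on $v$. Choose $s<S$ with $H_{s+1}-H_s\le1/8$. The distribution $\mu_u^{s+1}$ is the average of the $\mu_v^s$ over $v\in j(u)$. Therefore $H_{s+1}-H_s$ is the average of the relative entropies $\mathrm{KL}(\mu_v^s\,\|\,\mu_u^{s+1})$ over $v\in j(u)$. By coherence, these are all equal.

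Pinsker's inequality bounds the total variation distance by $\sqrt{\mathrm{KL}/2}$. Applying it with the partner $u'$ in place of $v$, we get $\mu_u^{s+1}(C)\le\mu_{u'}^s(C)+1/4$. By~\ref{C:entry} and~\ref{F:walk}, the right-hand side is at most $\eps+1/4\le1/3$.
\end{proof}

\section{The near-twin graph}
From now on, $j$ denotes a type of minimum degree, and $T\subseteq C$ is the set of vertices of type~$j$. We write $d=d_j$ and $h=h_j(j)$.

\begin{lemma}\label{lem:mintype}
We have $j=j^*$ and $h\ge1/(2S)$. Moreover, $j(w)\subseteq C$ for every $w\in C\setminus T$.
\end{lemma}
\begin{proof}
Let $j'\ne j^*$ be a type, and fix a vertex $x$. Each of the $d_{j'}$ vertices $v$ with $c(v,x)=j'$ has $h_{j'}(j)d$ vertices $w\in j(v)$ with $c(w,x)=j^*$. Lemma~\ref{lem:sparse} gives $d_{j'}h_{j'}(j)d\le4\eps d(d_{j'}+d)$. Since $d\le d_{j'}$, we obtain
\begin{equation}\label{eq:othertypes}
h_{j'}(j)\le8\eps\qquad\text{for every type }j'\ne j^*.
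\end{equation}
By Lemma~\ref{lem:escape}, some $w\in C$ satisfies $|j(w)\setminus C|\ge2d/(3S)$. By~\eqref{eq:overlap}, its type $j'$ satisfies $h_{j'}(j)\ge1/(2S)>8\eps$, so $j'=j^*$. Hence $h=h_{j^*}(j)\ge1/(2S)$. Now~\eqref{eq:othertypes}, applied to the type $j$ itself, forces $j=j^*$.

Finally, suppose that $w\in C$ and $v\in j(w)\setminus C$. The set $j(w)\cap j(v)$ has size $hd$, and by~\ref{C:entry} at most $\eps d$ of its vertices lie in $C$. Thus $|j(w)\setminus C|\ge(h-\eps)d>9\eps d$. By~\eqref{eq:overlap} and~\eqref{eq:othertypes}, we have $w\in T$.
\end{proof}

Let $\Gamma$ be the undirected graph formed by the color $j$. It is $d$-regular, and it is connected by primitivity. Adjacency and neighborhoods $N(u)$ refer to $\Gamma$. Adjacent vertices have exactly $\lambda=hd$ common neighbors.

Let $k$ be an integer nearest to $1/h$, and put $\delta=\eps k^2$. Then $1\le k=O(S)=O(\log n)$, and therefore
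\[\delta\log^5n=O(\eps_0).\]
In particular, error terms such as $O(\delta k^5)$ and $O(\delta S^2)$ are smaller than any constant we need.

\subsection{Lines}

\begin{lemma}\label{lem:lines}
We have $h=(1\pm O(\delta))/k$. For every vertex $u$, the set $N(u)$ has a partition into $k$ parts such that each part $L$ has the following properties:
\begin{enumerate}
\item $|L|=(1\pm O(\delta))d/k$,
\item every $v\in L$ is adjacent to all but an $O(\delta)$-fraction of $L$, and
\item for every $x\in V$, the color $c(x,w)$ is the same for all but an $O(\delta)$-fraction of the $w\in L$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $v\in N(u)$, put $\Lambda_v=N(u)\cap N(v)$. By Lemma~\ref{lem:sparse} with $A=N(u)$ and $x=v$, at most $4\eps d^2=O(\delta)\lambda^2$ edges join $\Lambda_v$ to $N(u)\setminus\Lambda_v$. The graph $\Gamma[N(u)]$ is $\lambda$-regular and $|\Lambda_v|=\lambda$. Hence all but $O(\delta)\lambda^2$ ordered pairs in $\Lambda_v$ are adjacent. For an arbitrary vertex $x$, Lemma~\ref{lem:sparse} now shows that all but $O(\delta)\lambda^2$ pairs $(w,w')\in\Lambda_v^2$ satisfy $c(x,w)=c(x,w')$. Thus $\Lambda_v$ has property~(c).

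Taking $x=v'\in N(u)$, we see that $|\Lambda_v\cap\Lambda_{v'}|$ is either $O(\delta)\lambda$ or $(1-O(\delta))\lambda$. The condition $|\Lambda_v\cap\Lambda_{v'}|\ge\lambda/2$ therefore defines an equivalence relation on $N(u)$. Let $L$ be the class of $v$. Every vertex of the symmetric difference $L\mathbin{\triangle}\Lambda_v$ is incident with at least $\lambda/2$ of the edges between $\Lambda_v$ and $N(u)\setminus\Lambda_v$. Hence $|L\mathbin{\triangle}\Lambda_v|=O(\delta)\lambda$, which gives (b) and~(c). The number of classes is $(1\pm O(\delta))/h=1/h\pm O(\delta k)$, so it equals $k$. The estimate for $h$ and property~(a) follow.
\end{proof}

We call these parts the \emph{lines at $u$}, and we denote the majority color in~(c) by $c(x,L)$. A line $L$ at $u$ is \emph{neutral for $x$} if $c(x,L)=c(x,u)$. Let $\ell(u,x)$ be the number of lines at $u$ that are neutral for $x$. For $i=c(u,x)$, we have
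\[h_j(i)=\ell(u,x)/k\pm O(\delta).\]
Thus the integer $\ell(u,x)$ depends only on $i$, and we also denote it by $\ell(i)$. We have $\ell(0)=0$ and $\ell(j)=1$. Equation~\eqref{eq:overlap} becomes
\begin{equation}\label{eq:C}
|i(u)\cap C|/d_i=1-\ell(i)/k\pm O(\delta)\qquad\text{for all }u\in T.
\end{equation}

\subsection{An invariant metric}
We want to show that $\ell$ is a metric. This would be easy if~\eqref{eq:C} held with $T$ in place of $C$, so we must control the vertices of other types. We first show that the densities of $T$ are also close to multiples of $1/k$.

\begin{lemma}\label{lem:z}
For every color $i$ there is a unique integer $z(i)$ such that
\begin{equation}\label{eq:T}
|i(u)\cap T|/d_i=z(i)/k\pm O(\delta k)\qquad\text{for all }u\in T.
\end{equation}
It satisfies $0\le z(i)=z(i^*)\le k-\ell(i)$. For every pair $(x,y)$ of color $i$, we have
\begin{equation}\label{eq:z}
z(i)=\sum_{L\text{ line at }y}\bigl(\ell(c(x,L))-\ell(i)\bigr).
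\end{equation}
\end{lemma}
\begin{proof}
Let $z$ be the right-hand side of~\eqref{eq:z}, and fix $u\in T$. Choose $v\in i(u)$ and then $w\in N(v)$ uniformly at random. By coherence, $c(u,w)$ has the same distribution as $c(x,y')$ for a uniform $y'\in N(y)$. By~\eqref{eq:C}, \ref{F:walk} and Lemma~\ref{lem:lines},
\[\Pr[v\in C]-\Pr[w\in C]=\frac{\mathbb E\,\ell(u,w)-\ell(i)}{k}\pm O(\delta)=\frac z{k^2}\pm O(\delta).\]
On the other hand, a step from $T$ leaves $C$ with probability $h\pm\eps$. A step from $C\setminus T$ never leaves $C$, and a step from outside enters $C$ with probability at most $\eps$. Hence the left-hand side equals $h\Pr[v\in T]\pm2\eps$. This proves~\eqref{eq:T} for the integer $z$, which is unique since $\delta k^2$ is small.

The set $T^2$ contains equally many pairs of colors $i$ and $i^*$, so $z(i)=z(i^*)$. The bounds on $z(i)$ follow from~\eqref{eq:C}, \eqref{eq:T} and $T\subseteq C$.
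\end{proof}

\begin{lemma}\label{lem:zj}
We have $z(j)=k-1$.
\end{lemma}
\begin{proof}
Since $z(0)=k$, we can choose a color $i$ of maximum degree subject to $z(i)>0$. Fix $x\in T$. Let $X_0,X_1,\dots$ be the random walk on $\Gamma$ with $X_0$ uniform in $i(x)$.

Call a step \emph{regular} if it goes to a vertex $w$ with $c(x,w)=c(x,L)$, where $L$ is the line at the current vertex that contains $w$. Each step is regular with probability $1-O(\delta)$. Suppose that a regular step leads from $i_1(x)$ to $i_2(x)$ with $i_1\ne i_2$. By coherence, every vertex of $i_1(x)$ then has at least $d/(2k)$ neighbors in $i_2(x)$. Lemma~\ref{lem:sparse} gives $d_{i_1}/(2k)\le4\eps(d_{i_1}+d_{i_2})$, and so $d_{i_2}>d_{i_1}$. Consequently, if the first $s$ steps are regular and one of them leaves $i(x)$, then $z(c(x,X_s))=0$.

We claim that $\ell(i^*)\ge k-1$. Otherwise, a step from $i(x)$ stays in $i(x)$ with probability $h_j(i^*)\le1-1.9/k$. By~\eqref{eq:T} and~\ref{F:walk}, for all $s<S$ we then have
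\[\Pr[X_s\in T]\le\frac{z(i)}k\Bigl(1-\frac{1.9}k\Bigr)^s+O(\delta S).\]
The walk can leave $C$ only from $T$. The probability that it does so within $S$ steps is thus at most
\[(h+\eps)\Bigl(\frac{z(i)}{1.9}+O(\delta S^2)\Bigr)\le0.6\,\frac{z(i)}k.\]
By Lemma~\ref{lem:escape}, however, this probability is at least $\frac23\Pr[X_0\in T]>0.6\,z(i)/k$. This proves the claim.

The same argument applies with $i^*$ in place of $i$. Together with the bounds in Lemma~\ref{lem:z}, we obtain $z(i)=1$ and $\ell(i)=\ell(i^*)=k-1$. Hence
\[\Pr[X_0\in T,\ X_1\in i(x)]=(k-1)/k^2\pm O(\delta k).\]
Every possible first step $(X_0,X_1)$ has probability $1/(d_id)$. By~\ref{C:entry}, at most $\eps d_id$ edges join $T$ to $i(x)\setminus C$. By~\eqref{eq:C} and~\eqref{eq:T}, at most $O(\delta k)d_id$ edges meet $i(x)\cap(C\setminus T)$. It follows that
\[\Pr[X_0\in T,\ X_1\in T]\ge(k-1)/k^2-O(\delta k).\]
By~\eqref{eq:T}, the left-hand side is $z(j)/k^2\pm O(\delta k)$. Thus $z(j)\ge k-1$, while $z(j)\le k-\ell(j)=k-1$.
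\end{proof}

Connectivity now extends this identity to all colors. We round after each step, so errors do not accumulate.

\begin{lemma}\label{lem:metric}
The following statements hold.
\begin{enumerate}
\item For every color $i$, we have $z(i)=k-\ell(i)$.
\item The function $\ell$ is a metric on $V$.
\item If a line $L$ at $y$ is not neutral for $x$, then $\ell(c(x,L))=\ell(x,y)+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\tau=|T|/n$. For a uniformly random pair $(u,v)$ of color $i$, equations~\eqref{eq:C} and~\eqref{eq:T} give
\[\Pr[u\in T,\ v\in C\setminus T]=\tau\Bigl(\frac{k-\ell(i)-z(i)}k\pm O(\delta k)\Bigr).\]
Part~(a) holds for the colors $0$ and $j$. Assume it holds for $i$, and suppose there are triples with $c(u,v)=i$, $c(v,w)=j$ and $c(u,w)=i'$. Choose one uniformly at random. If $w\in C\setminus T$, then $v\in C$ by Lemma~\ref{lem:mintype}. Using~\ref{F:count}, we obtain
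\[\Pr[u\in T,\ w\in C\setminus T]\le\Pr[u\in T,\ v\in C\setminus T]+\Pr[v\in T,\ w\in C\setminus T]=O(\delta k)\tau.\]
Hence the nonnegative integer $k-\ell(i')-z(i')$ is $O(\delta k^2)$, and so it is zero. As $\Gamma$ is connected, (a) follows by induction on the length of a path.

By~(a) and Lemma~\ref{lem:z}, the function $\ell$ is symmetric. For a uniformly random triple with any prescribed colors, we have
\[\Pr[u\in T,\ w\notin T]\le\Pr[u\in T,\ v\notin T]+\Pr[v\in T,\ w\notin T].\]
By~(a) and~\eqref{eq:T}, this yields the triangle inequality up to $O(\delta k^2)$, and hence exactly. The pairs with $\ell=0$ thus form an equivalence relation that is a union of color classes. Since $\ell(j)=1$ and $\X$ is primitive, this relation is equality. This proves~(b).

For~(c), let $i=c(x,y)$. In~\eqref{eq:z}, the $\ell(i)$ neutral lines contribute zero. Each of the other $k-\ell(i)$ lines contributes at most $1$, by~(b). By~(a), each of them contributes exactly $1$.
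\end{proof}

\section{Classifying configurations with a chunk}
We now recover the ground set of the Cameron sandwich. In a Johnson scheme, an element of the ground set corresponds to the family of all vertices containing it. This family is a large clique in the relation of having nonempty intersection, so we look for large cliques in the relation $\ell<k$.

\subsection{Points}
Put $R(u)=\{v:\ell(u,v)<k\}$ and $R'(u)=\{v:\ell(u,v)<k-1\}$. We say that $u$ and $v$ are \emph{related} if $v\in R(u)$. This relation is reflexive and symmetric. Write $D=|R(u)|$ and $\zeta=\delta k^2$, and recall that $\zeta k^3=O(\eps_0)$.

\begin{lemma}\label{lem:R}
For all vertices $u,w$, we have $|R'(u)|\le4\eps kD$ and
\[|R(u)\cap R(w)|=\bigl(1-\ell(u,w)/k\pm O(\zeta)\bigr)D.\]
\end{lemma}
\begin{proof}
At least two lines at each $v\in R'(u)$ are not neutral for $u$. By Lemma~\ref{lem:metric}(c), the vertex $v$ therefore has at least $d/k$ neighbors $v'\in R(u)$ with $c(v',u)\ne c(v,u)$. Lemma~\ref{lem:sparse} with $A=R(u)$ gives the first bound.

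Fix a color $i$, and let $\omega$ be the value of $|R(u)\cap R(w)|/D$ on pairs of this color. Choose $u\in T$ uniformly at random. Then choose $w\in i(u)$ and $x\in R(u)$ uniformly and independently. Let $E$ be the event that $w$ and $x$ are related, so that $\Pr[E]=\omega$. The conditional probability of $E$ given $u$ and $x$ depends only on $c(u,x)$. Moreover, $\ell(u,x)=k-1$ with probability $1-O(\delta)$. By~\eqref{eq:T} and Lemma~\ref{lem:metric}(a),
\begin{align*}
\Pr[E,\ x\in T]&=\omega/k\pm O(\delta k),\\
\Pr[w\in T,\ x\in T]&=(1-\ell(i)/k)/k\pm O(\delta k).
\end{align*}
It suffices to show that these two events differ with probability $O(\delta k)$.

We have $\Pr[w\in C\setminus T]=O(\delta k)$. If $w\notin C$, then $|R(w)\cap T|\le\eps D$ by~\ref{C:entry}. Hence $\Pr[E,\ x\in T,\ w\notin T]=O(\delta k)$.

For the other direction, suppose first that $u$ is uniform in $V$ rather than in $T$. Then $w,u,x$ is a walk as in~\ref{F:walk} with a uniform starting vertex. Since $z=0$ on unrelated pairs, \eqref{eq:T} shows that $w$ and $x$ are unrelated members of $T$ with probability $O(\delta k)|T|/n$. Conditioning on $u\in T$ gives $\Pr[\neg E,\ w\in T,\ x\in T]=O(\delta k)$.
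\end{proof}

A \emph{point} is an inclusion-maximal set of pairwise related vertices whose size is at least $D/(2k)$.

\begin{lemma}\label{lem:points}
Every point has size $(1\pm O(\zeta k^2))D/k$. For all vertices $u,w$, exactly $k-\ell(u,w)$ points contain both $u$ and $w$.
\end{lemma}
\begin{proof}
A vertex $w$ outside a point $a$ is unrelated to some $y\in a$. Since $a\subseteq R(y)$, Lemma~\ref{lem:R} gives
\begin{equation}\label{eq:outside}
|R(w)\cap a|=O(\zeta)D\qquad\text{whenever }w\notin a.
\end{equation}
In particular, distinct points share $O(\zeta)D$ vertices.

Let $\ell(u,x)=k-1$ and $Q=R(u)\cap R(x)$. Then $|Q|=(1/k\pm O(\zeta))D$. Every vertex of $R(u)\setminus Q$ is unrelated to $x$, and so is related to $O(\zeta)D$ vertices of $Q$. Call $y\in Q$ \emph{good} if it is related to at most $D/(10k)$ vertices of $R(u)\setminus Q$. By double counting, all but $O(\zeta k)D$ vertices of $Q$ are good. A good vertex $y$ is related to $u$, so Lemma~\ref{lem:R} gives $|R(y)\cap Q|\ge0.8D/k$. As $|Q|\le1.1D/k$, two good vertices $y,y'$ satisfy $|R(y)\cap R(y')|\ge D/(2k)$, and hence are related.

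The good vertices, together with $u$ and $x$, therefore extend to a point. This point lies in $Q$ and has the stated size. It is the only point inside $Q$, since distinct points have a small intersection. Conversely, let $a$ be any point and $u\in a$. Since $|a|>|R'(u)|$, some $x\in a$ has $\ell(u,x)=k-1$. Thus $a$ is one of the points just constructed.

Fix a vertex $u$. The points containing $u$ lie in $R(u)$ and cover $R(u)\setminus R'(u)$. There are fewer than $2k$ of them, because any $2k$ points cover at least $1.8D-O(\zeta k^2)D>D$ vertices. If $p$ of them contain $w$, then inclusion--exclusion and~\eqref{eq:outside} give
\[|R(u)\cap R(w)|=\sum_{a\ni u}|a\cap R(w)|\pm O(\zeta k^2)D=\bigl(p/k\pm O(\zeta k^2)\bigr)D.\]
By Lemma~\ref{lem:R}, the integers $p$ and $k-\ell(u,w)$ differ by $O(\zeta k^3)$, so they are equal.
\end{proof}

Every vertex lies in exactly $k$ points, and these points determine the vertex because $\ell$ is a metric. From now on, we identify each vertex with its set of $k$ points. Thus $\ell(u,w)=|u\setminus w|$, and every neighbor of $u$ has the form $u-a+a'$. For $a\in u$, put
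\[N_a(u)=\{v\in N(u):a\notin v\}.\]
We can now show that near twins are exact twins away from the two points in which they differ.

\begin{lemma}\label{lem:twins}
The lines at $u$ are the sets $N_a(u)$ with $a\in u$, and each has at least $100k$ elements. If $v=u-a+a'$ is adjacent to $u$, then $c(x,u)=c(x,v)$ for every vertex $x$ with $a,a'\notin x$.
\end{lemma}
\begin{proof}
The partner of a vertex in $T$ has a neighbor in $C$, so $\eps d\ge1$ by~\ref{C:entry}. Hence $d/k\ge k/\delta$, which gives the bound on the size of a line.

Let $L$ be a line at $u$, and let $v=u-a+a'\in L$. A common neighbor of $u$ and $v$ that contains $a$ has the form $u-b+a'$, and there are at most $k$ of these. By Lemma~\ref{lem:lines}(b), all but an $O(\delta)$-fraction of $L$ therefore lies in $N_a(u)$. So $a$ does not depend on the choice of $v\in L$, and $L\subseteq N_a(u)$. Conversely, for each $a\in u$ there is a vertex $x$ with $u\cap x=\{a\}$, as we saw in the proof of Lemma~\ref{lem:points}. By Lemma~\ref{lem:metric}(c), some neighbor of $u$ is disjoint from $x$, so $N_a(u)\ne\emptyset$. As there are $k$ lines, they are exactly the sets $N_a(u)$.

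Finally, let $a,a'\notin x$. No vertex of $N_a(u)$ is farther from $x$ than $u$ is. By Lemma~\ref{lem:metric}(c), this line is neutral for $x$, and so is the line $N_{a'}(v)$ at $v$. Every vertex of $N_a(u)$ that is adjacent to $v$ lies in $N_{a'}(v)$. The two lines thus agree up to an $O(\delta)$-fraction, and
\[c(x,u)=c(x,N_a(u))=c(x,N_{a'}(v))=c(x,v).\qedhere\]
\end{proof}

\subsection{Exchanging points}
Applying Lemma~\ref{lem:twins} with $x\in N_a(u)\setminus\{v\}$ shows that $\{u\}\cup N_a(u)$ is a clique of $\Gamma$. We call it a \emph{closed line} with \emph{base} $u\setminus\{a\}$. For each of its members $v=u-a+a'$, it equals $\{v\}\cup N_{a'}(v)$. Thus every vertex lies on exactly $k$ closed lines.

Next, we show that two exchanges can be carried out simultaneously.

\begin{lemma}\label{lem:square}
Let $v=u-a+a'$ and $w=u-b+b'$ be neighbors of $u$, where $a\ne b$ and $a'\ne b'$. Then $v-b+b'$ is a vertex adjacent to both $v$ and $w$.
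\end{lemma}
\begin{proof}
Put $I=u\setminus\{a,b\}$. We define a graph $H$ whose \emph{nodes} are the closed lines with a base containing $I$. Each node is labeled by the point of its base outside $I$. Every vertex containing $I$ lies on exactly two of these closed lines, and we regard it as an edge between them. Since vertices are determined by their points, $H$ is simple and the neighbors of a node have distinct labels. The degrees of $H$ are at least $100$ and lie within a factor $1.1$ of each other. Let $[P,Q]$ be $1$ if the nodes $P,Q$ are adjacent, and $0$ otherwise.

If two edges of $H$ have disjoint sets of labels, their common neighbors in $\Gamma$ are exactly the edges of $H$ that join an end of one to an end of the other. This number is determined by the color of the pair. Lemma~\ref{lem:twins} therefore implies the following. If $PP'$ is an edge, $Q$ and $Q'$ are neighbors of a node $Z$, and none of $Z,Q,Q'$ has the label of $P$ or $P'$, then
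\begin{equation}\label{eq:star}
[P,Q]+[P',Q]=[P,Q']+[P',Q'].
\end{equation}

The edges $v,u,w$ form a path $P_1P_2P_3P_4$ with four distinct labels. We must show that $[P_1,P_4]=1$. Suppose not, and put $\eta=[P_1,P_3]$. Let $P_5$ be any neighbor of $P_4$ whose label differs from those of $P_1,P_2,P_3$. This excludes at most three neighbors. Equation~\eqref{eq:star} for the edge $P_4P_5$ and $Z=P_2$ reads $1+[P_5,P_3]=[P_5,P_1]$. So $P_5$ is adjacent to $P_1$ but not to $P_3$. Equation~\eqref{eq:star} for the edge $P_1P_2$ and $Z=P_4$ then gives $[P_2,P_5]=\eta$. Thus all but at most three neighbors $Q$ of $P_4$ satisfy $[P_2,Q]=\eta$.

Fix one such node $P_5$. The path $P_3P_2P_1P_5$ also has distinct labels and nonadjacent ends. Hence all but at most three neighbors $Q$ of $P_5$ satisfy $[P_2,Q]=\eta$. Finally, by~\eqref{eq:star} for the edge $P_4P_5$ and $Z=P_2$, all but at most two neighbors of $P_2$ are adjacent to exactly one of $P_4$ and $P_5$. For $\eta=0$, these facts give $\deg P_2\le8$. For $\eta=1$, they give $\deg P_2\ge\deg P_4+\deg P_5-8$. Both contradict the degree bounds.
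\end{proof}

\begin{lemma}\label{lem:product}
There are $r,\kappa\ge1$ and a partition of the points into blocks $M_1,\dots,M_r$ of a common size $m\ge100k$ such that the vertices are exactly the sets that meet every block in $\kappa$ points. Two vertices $u,v$ are adjacent if and only if $|u\setminus v|=1$.
\end{lemma}
\begin{proof}
For $a\in u$, let $E_a(u)=\{e\notin u:u-a+e\in N(u)\}$. Consider a neighbor $v=u-a+e$ of $u$. Since $u$ and $v$ lie on a common closed line, $E_e(v)=E_a(u)-e+a$. Lemma~\ref{lem:square}, applied at $u$ and at $v$, gives
\begin{equation}\label{eq:transport}
E_b(v)\setminus\{a\}=E_b(u)\setminus\{e\}\qquad\text{for all }b\in u\setminus\{a\}.
\end{equation}
As $u$ and $v$ have the same degree, it follows that
\begin{equation}\label{eq:degree}
|\{b\in u\setminus\{a\}:a\in E_b(v)\}|=|\{b\in u\setminus\{a\}:e\in E_b(u)\}|.
\end{equation}
Call $a,b\in u$ \emph{linked} if $E_a(u)=E_b(u)$.

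Suppose that $a\ne b$ and that $E_a(u)\cap E_b(u)$ contains two distinct points $e,e'$. By Lemma~\ref{lem:square}, both $v=u-a+e$ and $v'=u-b+e$ are adjacent to $(u\setminus\{a,b\})\cup\{e,e'\}$. These three vertices share $k-1$ points, so they lie on one closed line. Thus $E_b(v)\cup\{b\}=E_a(v')\cup\{a\}$. This shows that $a\in E_b(v)$ and, by~\eqref{eq:transport}, that $a$ and $b$ are linked. In particular, every $b\ne a$ linked to $a$ is counted on both sides of~\eqref{eq:degree}, for every $e\in E_a(u)$.

If $b$ is not linked to $a$, we have just seen that $|E_a(u)\cap E_b(u)|\le1$. Since $|E_a(u)|>k$, some $e_0\in E_a(u)$ lies in none of these sets $E_b(u)$. Put $v_0=u-a+e_0$. By~\eqref{eq:degree}, we have $a\notin E_b(v_0)$ for all $b$ not linked to $a$. Any other $v=u-a+e\in N_a(u)$ is adjacent to $v_0$, and~\eqref{eq:transport} for the edge $v_0v$ gives $a\notin E_b(v)$ for these $b$ as well. Using~\eqref{eq:degree} again, we get $e\notin E_b(u)$. Hence $E_a(u)\cap E_b(u)=\emptyset$ whenever $a$ and $b$ are not linked.

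For each class of linked points of $u$, we form a block consisting of the class and the common set $E_a(u)$ of its members. These blocks are disjoint, and the neighbors of $u$ are obtained by exactly the exchanges within a block. By the last two paragraphs and~\eqref{eq:transport}, a neighbor $v=u-a+e$ satisfies $E_b(v)=E_b(u)-e+a$ if $b\neq a$ is linked to $a$, and $E_b(v)=E_b(u)$ if $b$ is not linked to $a$. So $v$ defines the same blocks as $u$. Since $\Gamma$ is connected, all vertices define the same blocks $M_1,\dots,M_r$. The vertices are then exactly the sets that meet each $M_s$ in a fixed number $\kappa_s$ of points.

The ends of an exchange within $M_s$ have $|M_s|-2$ common neighbors. Hence all blocks have size $m=\lambda+2$, which is at least $100k$ by Lemma~\ref{lem:twins}. A point of $M_s$ lies in $n\kappa_s/m$ vertices. Lemma~\ref{lem:points} therefore gives $|\kappa_s-\kappa_{s'}|=O(\zeta k^3)$, so the $\kappa_s$ are all equal.
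\end{proof}

\subsection{The overall classification}
We have identified $\Gamma$ as a Cartesian power of a Johnson graph. It remains to describe the other colors.

\begin{theorem}\label{thm:chunk}
There is a constant $\eps_0>0$ such that every primitive coherent configuration on $n$ vertices that has an $\eps$-chunk with $\eps\le\eps_0/\log^7n$ is a Cameron sandwich.
\end{theorem}
\begin{proof}
We use the description of $V$ in Lemma~\ref{lem:product} and check the two conditions of Definition~\ref{def:sandwich}.

\emph{(The vector determines the color.)} Consider two pairs of vertices with the same intersection $I$. As $m\ge100k$, there is a third pair with intersection $I$ whose remaining points occur in neither of them. Each of the two pairs can be turned into the third by exchanging its points outside $I$ one at a time. By Lemma~\ref{lem:twins}, these exchanges preserve the color. Hence $c(u,w)=f(u\cap w)$ for some function $f$.

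We must show that $f(I)$ depends only on the numbers $|I\cap M_s|$. It suffices to compare $I$ with $I'=I-a+b$, where $a\in I$ and $b\notin I$ lie in the same block. Choose a vertex $u\supseteq I$ with $b\notin u$, and put $u'=u-a+b$ and $J=u\setminus I=u'\setminus I'$. Choose vertices $w$ and $x$ with
\[w\cap(u\cup u')=J,\qquad x\cap u=I,\qquad x\cap w=\emptyset.\]
Then $c(u,w)=f(J)=c(u',w)$. By coherence, there is a vertex $x'$ with $c(u',x')=c(u,x)$ and $c(w,x')=c(w,x)$. Colors determine the sizes of intersections, so $|x'\cap u'|=|I|$ and $x'\cap J=\emptyset$. This forces $x'\cap u'=I'$, and thus $f(I')=f(I)$.

\emph{(The color determines the vector up to order.)} Let the \emph{shape} of $(u,w)$ be the Young diagram with row lengths $|(u\setminus w)\cap M_s|$, sorted by size. It has $\ell=\ell(u,w)$ boxes. We show by induction on $\ell$ that the color determines the shape. This is trivial for $\ell\le1$. For $\ell=2$, the pairs of the two possible shapes have four and two common neighbors, respectively.

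Let $\ell\ge3$. The color $c(u,w)$ determines the set of colors $c(v,w)$ with $v\in N(u)$ and $\ell(v,w)=\ell-1$. By induction, it determines the set of diagrams obtained by removing one box from the shape. If there are at least two such diagrams, the shape is their union. Otherwise the shape is a rectangle. It is again determined, because two different rectangles with $\ell$ boxes can share $\ell-1$ boxes only when $\ell=2$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\X$ be a primitive coherent configuration on $n$ vertices. Then $\X$ is a Cameron sandwich or $\theta(\Aut(\X))=O(\log^9n)$.
\end{theorem}
\begin{proof}
We may assume $\eps_0\le1$. If $\theta(\Aut(\X))\ge(20/\eps_0)\log^9n$, then Lemma~\ref{lem:chunk} provides an $\eps$-chunk with $\eps\le\eps_0/\log^7n$, and Theorem~\ref{thm:chunk} applies.
\end{proof}

We have not tried to optimize the exponent $9$. It cannot be lowered below $1$. Indeed, the rank-three configuration on the two-dimensional subspaces of $\mathbb F_2^t$, for $t\ge5$, is primitive and is not a Cameron sandwich. It has fewer than $4^t$ vertices, and its automorphism group contains $A_t$.

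\begin{thebibliography}{99}

\bibitem{Babai81}
L.~Babai. On the order of uniprimitive permutation groups. \emph{Ann. of Math.}, 113:553--568, 1981.

\bibitem{Babai14}
L.~Babai. On the automorphism groups of strongly regular graphs I. In \emph{Proc. ITCS}, pages 359--368, 2014.

\bibitem{Babai16}
L.~Babai. Graph isomorphism in quasipolynomial time. In \emph{Proc. STOC}, pages 684--697, 2016. Full version: arXiv:1512.03547.

\bibitem{Babai18}
L.~Babai. Groups, graphs, algorithms: the graph isomorphism problem. In \emph{Proc. International Congress of Mathematicians}, Rio de Janeiro, 2018.

\bibitem{Cameron}
P.~J. Cameron. Finite permutation groups and finite simple groups. \emph{Bull. London Math. Soc.}, 13:1--22, 1981.

\bibitem{DM}
J.~D. Dixon and B.~Mortimer. \emph{Permutation Groups}. Springer, 1996.

\bibitem{Eberhard}
S.~Eberhard. Hamming sandwiches. \emph{Combinatorica}, 43, 2023.

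\bibitem{EK}
A.~Erschler and A.~Karlsson. Homomorphisms to $\mathbb R$ constructed from random walks. \emph{Ann. Inst. Fourier}, 60:2095--2113, 2010.

\bibitem{GN}
M.~Grohe and D.~Neuen. Isomorphism for tournaments of small twin width. In \emph{Proc. ICALP}, pages 78:1--78:20, 2024.

\bibitem{KV}
V.~A. Kaimanovich and A.~M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11:457--490, 1983.

\bibitem{KivvaDRG}
B.~Kivva. A characterization of Johnson and Hamming graphs and proof of Babai's conjecture. \emph{J. Combin. Theory Ser. B}, 151:339--374, 2021.

\bibitem{Kivva4}
B.~Kivva. On the automorphism groups of rank-4 primitive coherent configurations. arXiv:2110.13861, 2021.

\bibitem{Metsch}
K.~Metsch. Improvement of Bruck's completion theorem. \emph{Des. Codes Cryptogr.}, 1:99--116, 1991.

\bibitem{RS}
S.~Ra{\ss}mann and P.~Schweitzer. Isomorphism of tournaments with bounded VC dimension. arXiv:2608.14486, 2026.

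\bibitem{SW}
X.~Sun and J.~Wilmes. Structure and automorphisms of primitive coherent configurations. arXiv:1510.02195, 2015.

\end{thebibliography}
\end{document}
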